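\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Instability of laminar flows in pipes with a disconnected wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional Navier--Stokes operator, linearized near
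Poiseuille flow in a straight pipe of arbitrary smooth cross-section. We prove
that if the cross-section is not simply connected, then the flow is unstable for
every sufficiently large Reynolds number $R$. More precisely, a wall with $N$
components carries $N-1$ growing Tollmien--Schlichting waves, with wavenumber of
order $R^{-1/7}$ and growth rate of order $R^{-3/7}$, and a connected wall
carries none. No symmetry or analyticity is assumed. The result holds for every
positive laminar flow that vanishes simply on the wall, and it covers grooved
channels and periodic arrays of rods.
\end{abstract}

\section{Introduction}

Let $D=\Omega\times\R$ be a straight pipe, with points $(x,x_3)$, in which a
fluid obeys the Navier--Stokes equations at Reynolds number $R$,
\begin{equation}\label{NS}
\begin{cases}
\partial_t{\bf v}-R^{-1}\Delta{\bf v}+{\bf v}\cdot\nabla{\bf v}=-\nabla{\rm p}\,,
\quad \Div{\bf v}=0 &\text{in }\R_+\times D\,,\\
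{\bf v}=0&\text{on }\R_+\times\partial D\,.
\end{cases}
\end{equation}
The cross-section $\Omega$ is a bounded connected domain with $C^\infty$
boundary, either in $\R^2$ or in a flat cylinder or torus. The components of
$\partial\Omega$ are denoted by $\Gamma_1,\dots,\Gamma_N$, where $N\ge1$.

Poiseuille flow is the steady solution ${\bf v}=U(x)\hat i_3$ with $-\Delta U=1$
in $\Omega$ and $U=0$ on $\partial\Omega$. By the maximum principle and Hopf's
lemma,
\begin{equation}\label{U}
U\in C^\infty(\overline\Omega)\,,\qquad U>0\ \text{ in }\Omega\,,\qquad
U=0\ \text{ and }\ s:=|\nabla U|>0\ \text{ on }\partial\Omega\,.
\end{equation}
We use nothing about $U$ except \eqref{U}, so flows maintained by an axial force
are included. Let $s_-=\min s$ and $s_+=\max s$.

Perturbations ${\bf u}(t,x)e^{i\alpha x_3}$, where $\alpha>0$,
${\bf u}=(u,u_3)$ and $u=(u_1,u_2)$, satisfy the linearized equation
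$\partial_t{\bf u}+\mathfrak T_{\alpha,R}{\bf u}=0$, with
\begin{equation}\label{T}
\mathfrak T_{\alpha,R}{\bf u}=\mathbb P\big[-R^{-1}(\Delta-\alpha^2){\bf u}
+i\alpha U{\bf u}+(\nabla U\cdot u)\,\hat i_3\big]\,.
\end{equation}
From here on $\nabla$, $\Delta$ and $\Div$ act on $x$ only. In \eqref{T},
$\mathbb P$ is the Leray projection, and the domain consists of the fields in
$H^2\cap H^1_0$ with $\Div u+i\alpha u_3=0$. The resolvent is compact, and an
eigenvalue $\Lambda$ is unstable when $\Re\Lambda<0$. Eigenvalues are counted
with algebraic multiplicity.

\begin{theorem}\label{main}
Let $U$ satisfy \eqref{U} and let $N\ge2$. There is $k_0>0$ such that, for each
$k\ge k_0$, one can find positive $R_0$ and $\gamma_0$ with the following
property. For all $R\ge R_0$ and $\alpha=kR^{-1/7}$, the operator
$\mathfrak T_{\alpha,R}$ has at least $N-1$ eigenvalues with
\[
\Re\Lambda\le-\gamma_0R^{-3/7}\,.
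\]
In particular, Poiseuille flow in any smooth pipe whose cross-section
$\Omega\subset\R^2$ is not simply connected is linearly unstable for all
sufficiently large $R$.
\end{theorem}

We can also locate and count these eigenvalues. Set
\begin{equation}\label{scal}
\beta=\alpha R\,,\qquad h=\beta^{-1/3}\,,\qquad
a=\frac{\alpha^2}{h}=(\alpha R^{1/7})^{7/3}\,,\qquad
\Lambda=i\alpha hz+\frac{\alpha^2}{R}\,.
\end{equation}
Thus $z$ measures the phase speed on the Airy scale $\beta^{-1/3}$. For
$b\in\C^N$ let $p_b$ solve (see Lemma \ref{outer})
\begin{equation}\label{pb}
\Div(U^{-2}\nabla p_b)=0\ \text{ in }\Omega\,,\qquad p_b=b_j\ \text{ on }\Gamma_j\,.
\end{equation}
Define real symmetric $N\times N$ matrices by
\begin{equation}\label{CSL}
\langle{\bf C}b,b\rangle=\int_\Omega\frac{|\nabla p_b|^2}{U^2}\,dx\,,\qquad
{\bf S}={\rm diag}\Big(\int_{\Gamma_j}\frac1s\Big)\,,\qquad
{\bf L}={\rm diag}\big(|\Gamma_j|\big)\,.
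\end{equation}
The kernel of ${\bf C}$ is spanned by ${\bf 1}=(1,\dots,1)$. Hence
${\bf S}^{-1}{\bf C}$ has the simple eigenvalue $0$ and $N-1$ positive
eigenvalues $\mu_1,\dots,\mu_{N-1}$.

\begin{theorem}\label{count}
Let $U$ satisfy \eqref{U}. There are positive $z_0$ and $a_0$, depending only on
$\Omega$ and $U$, such that the following holds for the sets
\[
K_\Upsilon=\{z\in\C\,|\,\Im z\ge0\,,\ z_0\le|z|\le\Upsilon\}\,.
\]
\begin{enumerate}
\item[(i)] Given $\alpha_0>0$ and $\Upsilon>z_0$, there exist $\beta_0$ and $C$
such that, if $\beta\ge\beta_0$, $0<\alpha\le\alpha_0$, and
$\mathfrak T_{\alpha,R}$ has an eigenvalue with $z\in K_\Upsilon$, then $N\ge2$
and $C^{-1}\le\alpha R^{1/7}\le C$.
\item[(ii)] Let $N\ge2$ and fix $a\ge a_0$. There are numbers
$z_1(a),\dots,z_{N-1}(a)$ with positive imaginary parts such that, for any
$\Upsilon>\max|z_n(a)|$ and all sufficiently large $\beta$, exactly $N-1$
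eigenvalues have $z\in K_\Upsilon$. These values of $z$ tend to the $z_n(a)$ as
$\beta\to\infty$. Moreover, as $a\to\infty$,
\begin{equation}\label{zn}
\frac{z_n(a)}a\to\frac1{\mu_n}\,,\qquad
s_-+o(1)\le\Big(\frac{2a}{\mu_n}\Big)^{1/2}\Im z_n(a)\le s_++o(1)\,.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{main} applies to concentric and eccentric annuli of every radius
ratio. A wire of any thickness, placed anywhere inside a circular pipe and
parallel to its axis, therefore makes the flow unstable at large $R$. Taking
$\Omega$ in a cylinder gives channels with longitudinal grooves of arbitrary
smooth shape. Taking it in a torus gives periodic arrays of rods, after doubling
the cell if it contains only one rod. In each case the principle of linearized
instability \cite[Theorem 5.1.3]{He} shows that the flow is also nonlinearly
unstable to perturbations of period $2\pi/\alpha$.
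\end{remark}

\begin{remark}
For the flat channel $(-1,1)\times\mathbb T$, with $U=U(x_1)$ not necessarily
even, one finds $\mu_1=(|U'(-1)|+|U'(1)|)/\int_{-1}^1U^2$. When $U=1-x_1^2$ this
gives the classical phase speed $4\alpha^2/15$ \cite{Lin}.
\end{remark}

That viscosity destabilizes plane Poiseuille flow was predicted by Heisenberg and
Lin, see \cite{Lin}. Grenier, Guo and Nguyen \cite{GGN} proved it for a class of
symmetric profiles, and Almog and Helffer \cite{AHems} proved stability outside
the predicted range of wavenumbers. For the parabolic profile, Li, Wang and Zhang
\cite{LWZ} have constructed both branches of the neutral curve, and Walters and
Bassom \cite{WB} have enclosed the critical Reynolds number. For general profiles
in a flat channel, Almog and Helffer \cite{AH} construct a damped eigenvalue on
the Airy scale. Their paper is our starting point: we ask in which geometries
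eigenvalues on that scale can grow. In the circular pipe they cannot, since Chen,
Wei and Zhang \cite{CWZ} prove stability there when $R$ and $\alpha R$ are large.
The hypothesis $N\ge2$ in Theorem \ref{main} therefore cannot be removed.

All of these proofs reduce the problem to ordinary differential equations. For
other cross-sections we know only of numerical and formal work. Concentric annuli
were studied by Mott and Joseph \cite{MJ}. Cotrell and Pearlstein \cite{CP}
concluded from their computations that no instability occurs when the radius
ratio is below about $0.115$, whereas Heaton \cite{Hea} found instability for
every ratio by numerical and asymptotic methods. Theorem \ref{main} proves
Heaton's conclusion. Eccentric annuli are treated numerically in \cite{MWNT}.
Smith \cite{Sm} studied general cross-sections by formal asymptotics. The
equation \eqref{wall} below, for the pressure on a wall with variable shear, goes
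back to his work (see also \cite{HS}).

Theorem \ref{count} says nothing about $|z|<z_0$ or about unbounded $z$. In
particular it does not assert that simply connected pipes are stable.
Computations indicate that sufficiently elongated ones are not \cite{KD}.

The proof reduces the eigenvalue problem to an $N\times N$ matrix acting on the
mean pressures on the walls. The main difficulty is that the normal and
tangential velocities are coupled at leading order, both near the wall and in the
interior, so that no scalar Orr--Sommerfeld equation is available. We work
instead with the cross-flow and the pressure, in weighted norms for which this
coupling is compact. An estimate for Couette flow in a half-space, uniform in the
tangential frequency, then controls the solution up to a compact term. That term
is removed by identifying its limits in the interior and on the wall.

The paper is organized as follows. Section 2 constructs a quasimode for each
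choice of wall pressures. Section 3 treats \eqref{pb} and the Dirichlet
Schr\"odinger operators that we need. Section 4 proves the half-space estimate.
Section 5 derives the estimate in $\Omega$ and proves both theorems.

\section{Quasimode construction}

\paragraph{The system for the cross-flow and the pressure.}
Throughout, $\|\cdot\|$ is the $L^2$ norm. Put
\[
\LL=-h^3\Delta+i(U-hz)\,,\qquad\rho=U+h\,,
\]
and define
\begin{equation}\label{B}
\B_{z,\alpha}(u,p)=\big(\LL u+\nabla p\,,\ \Delta p+2i\nabla U\cdot u-\alpha^2p\big)
\end{equation}
on
\[
\mathcal X=\{(u,p)\in H^3(\Omega;\C^2)\times H^2(\Omega)\,|\,u=0\text{ and }
\Div u=0\text{ on }\partial\Omega\}\,.
\]
Let ${\bf f}=(f,f_3)$ be smooth with $\mathbb P{\bf f}={\bf f}$. If the pressure
is written as $\alpha p$ and $u_3=i\alpha^{-1}\Div u$ is eliminated, the equation
$(\mathfrak T_{\alpha,R}-\Lambda){\bf u}=\alpha{\bf f}$ becomes
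\[
\LL u+\nabla p=f\,,\qquad\LL\Div u-i\nabla U\cdot u+\alpha^2p=\Div f\,.
\]
Subtracting the second equation from the divergence of the first shows that this
is equivalent to $\B_{z,\alpha}(u,p)=(f,0)$. Since
$\partial_z\B_{z,\alpha}(u,p)=(-ihu,0)$, the Jordan chains of
$\mathfrak T_{\alpha,R}$ correspond bijectively to those of the pencil
$z\mapsto\B_{z,\alpha}$.

Let $y$ be the distance to $\partial\Omega$ and let $\Omega_d=\{y<d\}$. We fix a
small $d$ and use in $\Omega_d$ the coordinates $(\theta,y)$, where $\theta$ is
arclength on $\partial\Omega$. The metric is $J^2d\theta^2+dy^2$ with
$J=1-\varkappa(\theta)y$. Write $u=w\,{\bf t}(\theta)+v\,{\bf n}(\theta)$, where
${\bf t}$ is the unit tangent and ${\bf n}$ the inner normal. In $\Omega_d$ the
equation $\B_{z,\alpha}(u,p)=(f,F)$ reads
\begin{subequations}\label{loc}
\begin{align}
-h^3(w_{yy}+J^{-2}w_{\theta\theta})+i(U-hz)w+J^{-1}p_\theta
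&=f\cdot{\bf t}+h^3\mathcal R_1u\,,\label{loca}\\
-h^3(v_{yy}+J^{-2}v_{\theta\theta})+i(U-hz)v+p_y
&=f\cdot{\bf n}+h^3\mathcal R_2u\,,\label{locb}\\
p_{yy}+J^{-2}p_{\theta\theta}+2i(U_yv+J^{-1}U_\theta w)-\alpha^2p
&=F+\varkappa J^{-1}p_y-y\varkappa'J^{-3}p_\theta\,.\label{locc}
\end{align}
\end{subequations}
Here $\mathcal R_1$ and $\mathcal R_2$ are first order operators with smooth
coefficients independent of $h$. Since ${\bf t}$ and ${\bf n}$ do not depend on
$y$, $\mathcal R_2u$ does not contain $w_y$. We measure the data by
\begin{equation}\label{N}
\NN(f,F)=\|\rho^{-1}f\|+\|\rho^{-2}f\cdot{\bf n}\|_{L^2(\Omega_d)}+\|\rho^{-1}F\|\,.
\end{equation}

\paragraph{Some heuristics.}
This paragraph is not used in the proofs. Without viscosity, and with $c=hz$, the
pressure satisfies $\Div((U-c)^{-2}\nabla p)=\alpha^2(U-c)^{-2}p$. For small $c$
the integral of $(U-c)^{-2}$ across the wall region is about $-1/(cs)$, which is
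large. This forces $p$ to be nearly a constant $b_j$ on each $\Gamma_j$, and
integration around the walls gives $c\,{\bf C}b=\alpha^2{\bf S}b$. There is thus
one slow neutral wave for each of the $N-1$ pressure differences. Viscosity
displaces the wall by the complex Stokes length $e^{i\pi/4}(\beta c)^{-1/2}$.
This replaces ${\bf S}$ by ${\bf S}+\nu{\bf L}$, where
\[
\nu=\nu(z)=e^{i\pi/4}z^{-3/2}\,,
\]
and moves all of these waves into $\Im c>0$.

\paragraph{The wall layer.}
Let $\Sigma=\{|z|\ge z_0\,,\ -\pi/12\le\arg z\le13\pi/12\}$. The number $z_0$
will be enlarged finitely many times, in a way that depends only on $\Omega$ and
$U$. For $z\in\Sigma$ and $0<s\le s_+$ set
\[
\sigma=e^{i\pi/6}s^{1/3}\,,\qquad\xi=-iz\sigma^{-2}\,,
\]
so that $|\arg\xi|\le11\pi/12$ and $\xi^{-3/2}=-s\nu$. Let
$A_1(\xi)=\int_\xi^{+\infty}\Ai$ and $A_2(\xi)=\int_\xi^{+\infty}A_1$. We use the
expansions \cite[10.4.59, 10.4.61]{AS} and integrate by parts along $\xi+\R_+$.
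With $E=\frac12\pi^{-1/2}\exp(-\frac23\xi^{3/2})$, and with relative errors
$\OO(|\xi|^{-3})$, this gives
\begin{align*}
\Ai&\simeq E\xi^{-1/4}\big(1-\tfrac5{48}\xi^{-3/2}\big)\,,&
\Ai'&\simeq-E\xi^{1/4}\big(1+\tfrac7{48}\xi^{-3/2}\big)\,,\\
A_1&\simeq E\xi^{-3/4}\big(1-\tfrac{41}{48}\xi^{-3/2}\big)\,,&
A_2&\simeq E\xi^{-5/4}\big(1-\tfrac{101}{48}\xi^{-3/2}\big)\,.
\end{align*}
Hence, for large $z_0$, the functions
\[
\mathcal F(s,z)=\frac32-\frac{\xi A_2(\xi)}{2\Ai(\xi)}\,,\qquad
\mathcal G(s,z)=-\frac{\Ai'(\xi)}{\xi A_1(\xi)}
\]
are holomorphic in $z\in\Sigma$, and both equal $1-s\nu+\OO(s^2|z|^{-3})$. Set
\[
\Theta(s,z)=\frac1s\exp\int_0^s\big(1-\mathcal F(\tau,z)\big)\frac{d\tau}\tau\,.
\]
Then $\partial_s\Theta=-\Theta\mathcal F/s$, and for $s\in[s_-,s_+]$ and large
$z_0$,
\begin{equation}\label{Theta}
\Theta=s^{-1}+\nu+\OO(|z|^{-3})\,,\qquad
s\Theta\mathcal G=1+\OO(|z|^{-3})\,,\qquad\Re\Theta>0\,.
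\end{equation}

Now let $z\in K_\Upsilon$ and $s\in[s_-,s_+]$. On the half-line $Y>0$ put
$r=1+Y$, and call $\varphi$ \emph{tempered} if $r^{-k}\varphi\in L^2$ for some
$k$. Let
\[
\A=-\partial_Y^2+i(sY-z)\,,\qquad
\mathcal Q=-\partial_Y\A+2is=\partial_Y^3-i(sY-z)\partial_Y+is\,.
\]
The tempered solutions of $\A\varphi=0$ are the multiples of
$\omega(Y)=\Ai(\xi+\sigma Y)/\Ai(\xi)$. The tempered solution of $\A\Psi=1$,
$\Psi(0)=0$, is
\[
\Psi=\Psi_*-\Psi_*(0)\,\omega\,,\qquad
\Psi_*(Y)=\int_0^\infty e^{-s^2\tau^3/3-i(sY-z)\tau}\,d\tau\,.
\]
Integration by parts in $\tau$ shows that
\begin{equation}\label{symb}
|\partial_s^k\partial_Y^l\Psi|\le C_{k,l}\,r^{-1-l}\,.
\end{equation}
Finally, let $\omega_2$ be the rapidly decaying solution of $\omega_2''=\omega$.

\begin{lemma}\label{layer}
Let $m_0,m_1\in\C$. The solutions of $\mathcal QV=m_0+2im_1Y\Psi$ for which $V''$
is tempered are
\begin{equation}\label{V}
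V=\frac{m_0}{is}+\frac{m_1}{2s}\Big[\Big(Y+\frac zs\Big)\Psi+\frac3{is}\Big]
+\gamma\Big(Y-\frac zs\Big)+B\omega_2\,,\qquad\gamma,B\in\C\,.
\end{equation}
Given $\gamma$, one can choose $B$ so that $V(0)=V'(0)=0$ if and only if
\begin{equation}\label{solv}
m_0+m_1\mathcal F/s=iz\mathcal G\gamma\,.
\end{equation}
\end{lemma}

\begin{proof}
From $\Psi''=i(sY-z)\Psi-1$ we get $\mathcal Q\Psi=2is\Psi$ and
$\mathcal Q(Y\Psi)=4isY\Psi-2iz\Psi-3$. As $\mathcal Q1=is$, the first two terms
of \eqref{V} form a particular solution. Since $(\mathcal QV)'=-\A V''$, we have
$\mathcal Q\omega_2=0$, and a homogeneous solution with tempered $V''$ differs
from a multiple of $\omega_2$ by an affine solution. The affine solutions are the
multiples of $Y-z/s$.

Let
\[
I_0=\int_0^\infty\omega\,dY=\frac{A_1(\xi)}{\sigma\Ai(\xi)}\ne0\,,\qquad
I_1=\int_0^\infty Y\omega\,dY=\frac{A_2(\xi)}{\sigma^2\Ai(\xi)}\,.
\]
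Then $\omega_2(0)=I_1$, $\omega_2'(0)=-I_0$, and $\Psi'(0)=I_0$ by Green's
formula. The condition $V'(0)=0$ gives $B=\gamma/I_0+zm_1/(2s^2)$. With this
value,
\[
isV(0)=m_0+\frac{m_1}s\Big(\frac32+\frac{izI_1}2\Big)
+\gamma\,\frac{isI_1-izI_0}{I_0}\,.
\]
Integrating $\A\omega=0$ gives $isI_1-izI_0=-\omega'(0)$. Since
$iz=-\sigma^2\xi$, the right-hand side equals
$m_0+m_1\mathcal F/s-iz\mathcal G\gamma$.
\end{proof}

We apply the lemma with $s=s(\theta)$, $m_0=m-P''$ and $m_1=s'P'$, where $P$ and
$m$ are functions on $\Gamma_j$ and primes denote $\theta$-derivatives. Condition
\eqref{solv} then becomes
\begin{equation}\label{wall}
(\Theta P')'-\Theta m=-iz\,\Theta\mathcal G\gamma\qquad\text{on }\Gamma_j\,.
\end{equation}

\paragraph{Construction of the quasimode.}
By Lemma \ref{outer} below, $y^{-3}(p_b-b_j)$ is smooth up to $\Gamma_j$. Let
$\Phi_b$ be the boundary value of $U^{-2}\partial_yp_b$. Green's formula gives
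$({\bf C}b)_j=-\int_{\Gamma_j}\Phi_b\,d\theta$. For $z\in\Sigma$ define a matrix
${\bf M}(z)$ by
\begin{equation}\label{M}
({\bf M}(z)b)_j=-z\int_{\Gamma_j}s\Theta\mathcal G\,\Phi_b\,d\theta
\Big/\int_{\Gamma_j}\Theta\,d\theta\,.
\end{equation}
It is holomorphic and satisfies ${\bf M}(z){\bf 1}=0$. By \eqref{Theta},
\begin{equation}\label{Mas}
{\bf M}(z)=z\big({\bf S}+\nu{\bf L}+\OO(|z|^{-3})\big)^{-1}
\big({\bf C}+\OO(|z|^{-3})\big)\,.
\end{equation}
Fix a smooth partition of unity $\chi_1,\dots,\chi_N$ on $\overline\Omega$ with
$\chi_j=1$ on the component of $\Omega_d$ adjacent to $\Gamma_j$. For $g\in\C^N$
write $g\cdot\chi=\sum g_j\chi_j$. Let $[p]\in\C^N$ be the vector of the mean
values of $p$ on the $\Gamma_j$.

\begin{proposition}\label{quasi}
For $z\in K_\Upsilon$, $\alpha\ge0$, $h\le1$ and $b\in\C^N$ there is
$(u^{app},p^{app})\in\mathcal X$ with $[p^{app}]=b$ such that
\[
\B_{z,\alpha}(u^{app},p^{app})=(f\,,\,F+h\,g^{app}\cdot\chi)\,,\qquad
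g^{app}=({\bf M}(z)-a)b\,,
\]
and $\NN(f,F)\le C_\Upsilon(h+\alpha^2)|b|$.
\end{proposition}

\begin{proof}
Let $|b|=1$. The field $u_b=iU^{-1}\nabla p_b$ is smooth on $\overline\Omega$,
and
\begin{equation}\label{core}
iUu_b+\nabla p_b=0\,,\qquad\Delta p_b+2i\nabla U\cdot u_b=0\,.
\end{equation}
Near the wall $u_b=\gamma y\,{\bf n}+\OO(y^2)$, where $\gamma=is\Phi_b$.

On $\Gamma_j$ take this $\gamma$ and the constant $m=({\bf M}(z)b)_j$. By
\eqref{M}, the function $\Theta m-iz\Theta\mathcal G\gamma$ has integral zero.
Since also $\int_{\Gamma_j}\Theta^{-1}\ne0$, equation \eqref{wall} has a smooth
periodic solution $P$ with mean zero. Let $V(\theta,Y)$ be the function \eqref{V}
with $V=V_Y=0$ at $Y=0$, and set
\[
W=-P'\Psi\,,\qquad\tilde V=V-\gamma Y\,,\qquad
\Pi=\int_0^Y\big(iz\gamma Y'-\A\tilde V\big)\,dY'\,.
\]
Since $\mathcal QY=iz$, these functions satisfy
\begin{equation}\label{corr}
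\A W+P'=0\,,\quad\A\tilde V+\Pi_Y=iz\gamma Y\,,\quad
P''+\Pi_{YY}+2i(s\tilde V+s'YW)=m\,.
\end{equation}
By \eqref{symb}, the derivatives $\partial_\theta^k\partial_Y^l$ of $W$,
$\tilde V$ and $\Pi$ are respectively $\OO(r^{-1-l})$, $\OO(r^{-l})$ and
$\OO(r^{2-l})$.

Let $\chi_0(y)$ be a cutoff supported in $y<d$ and equal to $1$ for $y\le d/2$.
With $Y=y/h$, so that $hr$ is comparable to $\rho$, define
\[
u^{app}=u_b+\chi_0\,(W{\bf t}+h\tilde V{\bf n})\,,\qquad
p^{app}=p_b+\chi_0\,(hP+h^3\Pi)\,.
\]
On the wall $u^{app}=0$ and $\Div u^{app}=\gamma+\tilde V_Y=0$. Also
$[p^{app}]=b$.

For $y\ge d/2$ the correctors and all their derivatives are $\OO(h)$, so that
$|f|+|F|\le C(h+\alpha^2)$ there by \eqref{core}. For $y\le d/2$ we use
\eqref{loc}, \eqref{core}, the expansion $U=sy+\OO(y^2)$, and
$hg^{app}_j=hm-\alpha^2b_j$. This gives
\begin{align*}
f\cdot{\bf t}&=h(\A W+P')+\OO(h\rho)\,,\\
f\cdot{\bf n}&=h^2(\A\tilde V+\Pi_Y-iz\gamma Y)+\OO(h\rho^2)\,,\\
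F&=h\big(P''+\Pi_{YY}+2i(s\tilde V+s'YW)-m\big)-\alpha^2(p^{app}-b_j)+\OO(h\rho)\,.
\end{align*}
The leading terms vanish by \eqref{corr}, and $p^{app}-b_j=\OO(\rho)$.
\end{proof}

\section{Preliminaries}

\subsection{Hardy's inequality and the outer problem}

We use Hardy's inequalities on an interval $(0,\ell)$: if $\varphi(0)=0$, then
\begin{equation}\label{hardy}
\|y^{-1}\varphi\|\le2\|\varphi'\|\,,\qquad
\|y^{-2}\varphi\|\le\tfrac23\|y^{-1}\varphi'\|\,.
\end{equation}
They remain true with $y$ replaced by $y+y_0$, $y_0>0$. Let $\mathcal H$ be the
space of $p$ with $U^{-1}p$ and $U^{-1}\nabla p$ in $L^2(\Omega)$. Its elements
vanish on $\partial\Omega$, so \eqref{hardy} and Poincar\'e's inequality give
$\|U^{-2}p\|\le C\|U^{-1}\nabla p\|$. Cutting off near the wall then shows that
$C_c^\infty(\Omega)$ is dense in $\mathcal H$.

\begin{lemma}\label{outer}
(i) If $\alpha\ge0$ and $p\in\mathcal H$ solves
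$\Div(U^{-2}\nabla p)=\alpha^2U^{-2}p$, then $p=0$.

(ii) Problem \eqref{pb} has a unique solution in $b\cdot\chi+\mathcal H$, and
$y^{-3}(p_b-b_j)$ is smooth up to $\Gamma_j$.
\end{lemma}

\begin{proof}
For (i), test the equation against $p$. Existence and uniqueness in (ii) follow
from the Lax--Milgram lemma. Near $\Gamma_j$ the function $\tilde p=p_b-b_j$
solves
\[
\partial_y(y^{-2}c_1\tilde p_y)+\partial_\theta(y^{-2}c_2\tilde p_\theta)=0
\]
with smooth positive $c_1,c_2$. The weight $y^{-2}$ commutes with translations in
$\theta$. Difference quotients and \eqref{hardy} therefore give
$y^{-1}\nabla\partial_\theta^k\tilde p\in L^2$ and
$y^{-2}\partial_\theta^k\tilde p\in L^2$ for every $k$.

Put $q=y^{-2}c_1\tilde p_y$. By the equation, $\partial_\theta^kq_y\in L^2$ for
every $k$. Hence $q$ is a continuous function of $y\in[0,d/2]$ with values in
$C^\infty(\Gamma_j)$. Moreover,
\[
y^{-3}\tilde p=\int_0^1\tau^2\,\frac q{c_1}(\theta,\tau y)\,d\tau\,,\qquad
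q_y=-y\,\partial_\theta\big(c_2\,\partial_\theta(y^{-3}\tilde p)\big)\,.
\]
If $q$ is $C^l$ in $y$, then so is $y^{-3}\tilde p$, and then $q$ is $C^{l+1}$.
Induction on $l$ completes the proof.
\end{proof}

\subsection{Dirichlet Schr\"odinger estimates}

From now on $z\in K_\Upsilon$, $s\in[s_-,s_+]$ and $h\le1$, and constants may
depend on $\Upsilon$. For $\eta\ge0$ let $\A_\eta=\A+\eta^2$ and
$\langle\eta\rangle=(1+\eta^2)^{1/2}$. Put $\xi_\eta=\sigma^{-2}(\eta^2-iz)$.
Since $-5\pi/6\le\arg\xi_\eta\le\pi/6$, we have $\Ai(\xi_\eta)\ne0$. The tempered
solutions of $\A_\eta\varphi=0$ are the multiples of
\[
\omega_\eta(Y)=\Ai(\xi_\eta+\sigma Y)/\Ai(\xi_\eta)\,.
\]

\begin{lemma}\label{dir}
(i) For $\varphi\in H^2(\Omega)\cap H^1_0(\Omega)$,
\begin{equation}\label{dir1}
\|\varphi\|+h^{3/2}\|\rho^{-1/2}\nabla\varphi\|\le C\|\rho^{-1}\LL\varphi\|\,.
\end{equation}
(ii) Let $k\in\R$ and $r^kG\in L^2(\R_+)$. The problem $\A_\eta\varphi=G$,
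$\varphi(0)=0$, has a unique tempered solution $\varphi=\A_\eta^{-1}G$, and
\begin{equation}\label{dir2}
\|r^{k+1}\varphi\|+\eta^2\|r^k\varphi\|\le C_k\|r^kG\|\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{hardy} and $\Im z\ge0$, for $\epsilon>0$ we have
\[
\Re\big[(1-i\epsilon)\langle\LL\varphi,\varphi\rangle\big]\ge
\tfrac12h^3\|\nabla\varphi\|^2+
\int_\Omega\big(ch^3U^{-2}+\epsilon U-\epsilon\Upsilon h\big)|\varphi|^2\,.
\]
Since $ch^3U^{-2}+\epsilon U/2\ge c'\epsilon^{2/3}h$, we can fix $\epsilon$ so
small that the right-hand side dominates a positive multiple of
$\mathsf q(\varphi)=h^3\|\nabla\varphi\|^2+\|\rho^{1/2}\varphi\|^2$.

Let $\mathsf w=(U+Mh)^l$. Then $|\nabla\log\mathsf w|\le C_l/(Mh)$, so
conjugating $\LL$ by $\mathsf w$ changes its quadratic form by at most
$C_lM^{-1}\mathsf q$. For $M$ large and fixed we obtain
\begin{equation}\label{coer}
\mathsf q(\mathsf w\varphi)\le C\,|\langle\LL\varphi,\mathsf w^2\varphi\rangle|\,.
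\end{equation}
Taking $l=-1/2$ gives \eqref{dir1}.

The same argument applies on $\R_+$ with $h=1$ and $U=sY$, and with
$\eta^2\|\varphi\|^2$ added to $\mathsf q$. The Lax--Milgram lemma for the
conjugated form gives existence, and uniqueness holds because $\omega_\eta(0)=1$.
Taking $l=k+1/2$ and then $l=k$ in \eqref{coer} gives \eqref{dir2}.
\end{proof}

\section{A no-slip problem on the half-line}

As in \cite{CLWZ,AHarma}, we pass from Dirichlet to no-slip conditions by adding
an Airy corrector. This requires the following lower bound.

\begin{lemma}\label{airy}
If $z_0$ is large enough, depending only on $s_\pm$, then for all $\eta\ge0$
\[
\|r^2\omega_\eta\|\le C\langle\eta\rangle^{-1/2}\,,\qquad
\Big|\int_0^\infty e^{-\eta Y}\omega_\eta\,dY\Big|\ge C^{-1}\langle\eta\rangle^{-1}\,.
\]
\end{lemma}

\begin{proof}
We have
$\omega_\eta-e^{-\langle\eta\rangle Y}
=\A_\eta^{-1}\big[(1-i(sY-z))e^{-\langle\eta\rangle Y}\big]$. By \eqref{dir2},
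$\|r^2(\omega_\eta-e^{-\langle\eta\rangle Y})\|\le C\langle\eta\rangle^{-5/2}$.
This proves the first bound, and also the second one for large $\eta$. By
compactness, it remains to show that the integral never vanishes.

Rotating the contour to $Y=\tau/\sigma$, $\tau>0$, we write the integral as
\[
\frac1\sigma\int_0^\infty e^{-\eta\tau/\sigma}\,
\frac{\Ai(\xi_\eta+\tau)}{\Ai(\xi_\eta)}\,d\tau\,.
\]
Note that $|\xi_\eta|\ge s^{-2/3}\max(z_0,\eta^2)$. The points
$\zeta=\xi_\eta+\tau$ satisfy $|\zeta|\ge|\xi_\eta|/2$ and
$|\arg\zeta|\le5\pi/6$. Hence
$(\Ai'/\Ai)(\zeta)=-\zeta^{1/2}(1+\OO(|\xi_\eta|^{-3/2}))$, and the integrand is
bounded by $\exp(-c|\xi_\eta|^{1/2}\tau)$. After rescaling $\tau$ by
$|\xi_\eta|^{-1/2}$, dominated convergence shows that the integral equals
$(1+o(1))/(\eta+\sigma\xi_\eta^{1/2})$ as $|\xi_\eta|\to\infty$. This is uniform
in the parameters, because $|\arg(\sigma\xi_\eta^{1/2})|\le\pi/4$ makes the
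denominator comparable to $|\xi_\eta|^{1/2}$.
\end{proof}

\begin{proposition}\label{model}
Let $\eta>0$ and $\mathcal D=\partial_Y^2-\eta^2$. Let $v,p\in H^2(\R_+)$ have
bounded support and satisfy
\begin{equation}\label{mod}
\A_\eta v+p'=f\,,\qquad\mathcal Dp+2isv=F\,,\qquad v(0)=v'(0)=0\,.
\end{equation}
Then, with $\NN_0=\|r^{-2}f\|+\|r^{-1}F\|$ and $C$ independent of $\eta$,
\[
\|r^{-1}v\|+\eta^2\|r^{-2}v\|+\|r^{-2}p'\|+\eta^2\|Yr^{-2}p\|
+\min(\eta,\eta^2)\|r^{-1}p\|\le C\NN_0\,.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Estimate $v$.} We argue by duality. Let $G=r^{-2}\bar v$, and let
$\zeta_0\in H^1_0(\R_+)$ solve $\mathcal D\zeta_0=G$. The energy identity and
\eqref{hardy} give
$\|\zeta_0'\|+\langle\eta\rangle\|r^{-1}\zeta_0\|\le C\|rG\|$. Choose $B$ so that
$\zeta=\zeta_0+Be^{-\eta Y}$ satisfies $\int_0^\infty\zeta\omega_\eta=0$. By
Lemma \ref{airy}, $|B|\le C\langle\eta\rangle^{-1/2}\|rG\|$, and therefore
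\[
\|\zeta'\|+\|r^{-1}\zeta\|\le C\|rG\|\,.
\]
Let $\psi=\A_\eta^{-1}\zeta$. Green's formula gives
$\psi'(0)=\int_0^\infty\zeta\omega_\eta=0$, and the equation at $Y=0$ gives
$\mathcal D\psi(0)=-B$. Differentiating the equation, we thus find
\[
\psi'=\A_\eta^{-1}(\zeta'-is\psi)\,,\qquad
\mathcal D\psi=-B\omega_\eta+\A_\eta^{-1}(G-2is\psi')\,.
\]
Applying \eqref{dir2} successively with $k=-1,0,1$ yields
\[
\|\psi\|+\|r\psi'\|+\|r^2\mathcal D\psi\|\le C\|rG\|=C\|r^{-1}v\|\,.
\]
Multiply the two equations in \eqref{mod} by $\mathcal D\psi$ and $\psi'$
respectively, add, and integrate. The pressure terms form the derivative of
$p'\psi'-\eta^2p\psi$, which vanishes at $0$. Hence
\[
\int_0^\infty(f\,\mathcal D\psi+F\psi')
=\int_0^\infty v\,(\A_\eta\mathcal D\psi+2is\psi')=\|r^{-1}v\|^2\,,
\]
and consequently
\begin{equation}\label{vest}
\|r^{-1}v\|+\|r^{-1}\mathcal Dp\|\le C\NN_0\,.
\end{equation}

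\emph{Step 2: Decompose $p$.} Let $Y_1=0$ if $\eta\ge2$, and $Y_1=2/\eta$
otherwise. On $(Y_1,\infty)$ we have $r^{-1}\le\eta/2$, and we write
$p=p(Y_1)e^{-\eta(Y-Y_1)}+p_1$. Since $p_1(Y_1)=0$,
\[
-\Re\int_{Y_1}^\infty r^{-2}\bar p_1\,\mathcal Dp
=\int_{Y_1}^\infty|(p_1/r)'|^2+(\eta^2-r^{-2})|p_1/r|^2\,.
\]
With norms taken on $(Y_1,\infty)$, this gives
\begin{equation}\label{p1}
\eta^2\|r^{-1}p_1\|+\eta\|r^{-1}p_1'\|\le C\NN_0\,.
\end{equation}

\emph{Step 3: Estimate $p$ for $\eta\ge2$.} Integrate the first equation in
\eqref{mod} against $e^{-\eta Y}$. The term $\mathcal Dv$ drops out by the
boundary conditions, so that
\[
\tfrac12p(0)=\int_0^\infty e^{-\eta Y}\big(p_1'+i(sY-z)v-f\big)\,dY\,.
\]
Thus $|p(0)|\le C\eta^{-1/2}\NN_0$. Together with \eqref{p1}, this bounds the
three pressure terms.

\emph{Step 4: Estimate $p$ for $\eta<2$.} The vector $X=(v,v',p',\eta^2p)$ solves
\[
X_1'=X_2\,,\quad X_2'=(\eta^2+i(sY-z))X_1+X_3-f\,,\quad
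X_3'=X_4-2isX_1+F\,,\quad X_4'=\eta^2X_3\,.
\]
For any $\eta\in[0,2]$, a solution of the homogeneous system with $X_1=0$ on
$(0,1)$ vanishes identically. The parameters range over a compact set, so
Duhamel's formula gives
\[
|X(0)|\le C\big(\|v\|_{L^2(0,1)}+\|f\|_{L^2(0,1)}+\|F\|_{L^2(0,1)}\big)\le C\NN_0\,.
\]
Next,
\[
\eta^2p(Y)=\eta^2p(0)\cosh\eta Y+\eta p'(0)\sinh\eta Y
+\eta\int_0^Y\sinh\big(\eta(Y-Y')\big)\,\mathcal Dp(Y')\,dY'\,.
\]
By \eqref{vest}, it follows that $\eta^2|p|\le C(1+\eta^2r^{5/2})\NN_0$ on
$[0,Y_1]$. Hence $\eta^2\|r^{-1}p\|_{L^2(0,Y_1)}\le C\NN_0$ and
$\eta^2|p(Y_1)|\le C\eta^{-1/2}\NN_0$. As
$\|r^{-1}e^{-\eta(Y-Y_1)}\|_{L^2(Y_1,\infty)}\le\eta^{1/2}$, we conclude from
\eqref{p1} that $\eta^2\|r^{-1}p\|\le C\NN_0$. Then $\|r^{-1}p''\|\le C\NN_0$ by
\eqref{vest}, and \eqref{hardy}, applied to $p'-p'(0)$, gives
$\|r^{-2}p'\|\le C\NN_0$.

In both cases \eqref{dir2} finally gives
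$\eta^2\|r^{-2}v\|\le C\|r^{-2}(f-p')\|\le C\NN_0$.
\end{proof}

\section{Existence of eigenvalues}

\subsection{Boundary layer estimates}

\begin{proposition}\label{semi}
There exist positive $\delta$, $h_0$ and $C$ such that, if $h\le h_0$,
$z\in K_\Upsilon$, $(u,p)\in\mathcal X$ and $\B_{z,0}(u,p)=(f,F)$, then
\[
\|u\|+\|\rho^{-1}\nabla p\|+\|\rho^{-1}v\|_{L^2(\Omega_\delta)}
+\|\rho^{-2}p_y\|_{L^2(\Omega_\delta)}\le C\big(\|\rho^{-1}p\|+\NN(f,F)\big)\,.
\]
\end{proposition}

\begin{proof}
Let $Z=\|\rho^{-1}\nabla p\|+\|\rho^{-1}p\|+\NN(f,F)$. By \eqref{dir1} and
$\rho\ge h$,
\begin{equation}\label{uest}
\|u\|+h^3\|\rho^{-2}\nabla u\|+h^3\|\rho^{-2}u\|+\|\Delta p\|\le CZ\,.
\end{equation}

\emph{Step 1: Constant coefficients.} Let $v_*,p_*$ be $H^2$ functions of bounded
support in the half-plane $y\ge0$, with $v_*=\partial_yv_*=0$ at $y=0$. For a
constant $s_0\in[s_-,s_+]$ put
\[
f_*=-h^3(\partial_y^2+\partial_\theta^2)v_*+i(s_0y-hz)v_*+\partial_yp_*\,,\qquad
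F_*=(\partial_y^2+\partial_\theta^2)p_*+2is_0v_*\,.
\]
Take the Fourier transform in $\theta$, with dual variable $n$, and set $y=hY$
and $\eta=h|n|$. Then $(v_*,h^{-2}p_*)$ solves \eqref{mod} with data
$(h^{-1}f_*,F_*)$. Write $\rho$ also for the comparable weight $y+h$, and let
$\mathsf m$ be the Fourier multiplier $\min(n^2,|n|/h)$. Proposition \ref{model}
gives
\begin{multline}\label{half}
\mathcal E:=\|\rho^{-1}v_*\|+h^3\|\rho^{-2}\partial_\theta^2v_*\|
+\|\rho^{-2}\partial_yp_*\|+\|y\rho^{-2}\partial_\theta^2p_*\|
+\|\rho^{-1}\mathsf mp_*\|\\
\le C\big(\|\rho^{-2}f_*\|+\|\rho^{-1}F_*\|\big)\,.
\end{multline}

\emph{Step 2: Localize.} Choose finitely many cutoffs
$\vartheta=\vartheta_1(\theta)\vartheta_2(y)$ whose sum is $1$ on
$\Omega_\delta$. Each is supported in a set
$\{|\theta-\theta_0|<\delta,\ y<2\delta\}$, and $\vartheta_2=1$ for $y\le\delta$.
Apply \eqref{half} to $v_*=\vartheta v$ and $p_*=\vartheta p$, with
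$s_0=s(\theta_0)$. By \eqref{locb} and \eqref{locc},
\begin{align*}
f_*&=\vartheta f\cdot{\bf n}-i(U-s_0y)v_*+h^3(J^{-2}-1)\partial_\theta^2v_*
+\vartheta_yp+\OO_\delta\big(h^3|\nabla u|+h^3|u|\big)\,,\\
F_*&=\vartheta F-2i(U_y-s_0)v_*-(J^{-2}-1)\partial_\theta^2p_*
+\OO_\delta\big(y|u|+|\nabla p|+|p|\big)\,.
\end{align*}
On the support of $\vartheta$, and for $h\le\delta$, we have
\[
|U-s_0y|\le C\delta y\,,\quad|U_y-s_0|\le C\delta\,,\quad
|J^{-2}-1|\le Cy\,,\quad\rho\le C\delta\,.
\]
Also $\vartheta_y$ is supported in $y\ge\delta$. In view of \eqref{uest},
inequality \eqref{half} becomes $\mathcal E\le C\delta\mathcal E+C_\delta Z$,
with $C$ independent of $\delta$. We fix a small $\delta$ and obtain
$\mathcal E\le CZ$. Summing over the cutoffs gives
\begin{equation}\label{vp}
\|\rho^{-1}v\|_{L^2(\Omega_\delta)}+\|\rho^{-2}p_y\|_{L^2(\Omega_\delta)}\le CZ\,.
\end{equation}

\emph{Step 3: Absorb $\nabla p$.} Let $h\le\epsilon\le\delta$. Since
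$|n|\le\epsilon\min(n^2,|n|/h)+\epsilon^{-1}$, the bound on $\mathcal E$ gives
\[
\|\rho^{-1}p_\theta\|_{L^2(\Omega_\delta)}\le C\epsilon Z+C_\epsilon\|\rho^{-1}p\|\,.
\]
By \eqref{vp}, $\|\rho^{-1}p_y\|_{L^2(\Omega_\epsilon)}\le C\epsilon Z$. In the
interior, integration by parts with a cutoff gives
\[
\|\rho^{-1}\nabla p\|_{L^2(\Omega\setminus\Omega_\epsilon)}
\le\epsilon\|\Delta p\|+C_\epsilon\|p\|\,.
\]
Hence $\|\rho^{-1}\nabla p\|\le C\epsilon Z+C_\epsilon\|\rho^{-1}p\|$. For small
$\epsilon$ it follows that $Z\le C(\|\rho^{-1}p\|+\NN(f,F))$. Combining this with
\eqref{uest} and \eqref{vp} proves the proposition.
\end{proof}

\subsection{A uniform estimate}

\begin{proposition}\label{unif}
Given $\alpha_0$ and $\Upsilon$, there exist positive $h_0$ and $C$ with the
following property. Let $h\le h_0$, $0\le\alpha\le\alpha_0$ and
$z\in K_\Upsilon$. If $(u,p)\in\mathcal X$ and $g\in\C^N$ satisfy
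\[
\B_{z,\alpha}(u,p)=(f\,,\,F+h\,g\cdot\chi)\,,\qquad[p]=0\,,
\]
then $\|\rho^{-1}p\|+h^{1/2}|g|\le C\NN(f,F)$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence, whose index we omit, along which
\begin{equation}\label{norm}
h\to0\,,\qquad\NN(f,F)\to0\,,\qquad\|\rho^{-1}p\|+h^{1/2}|g|=1\,.
\end{equation}
We pass to subsequences freely. We may assume that $h^{1/2}g\to\hat g$ and that
$z$ and $\alpha$ converge, and we denote their limits by the same letters. Since
$\|\rho^{-1}\|\le Ch^{-1/2}$, Proposition \ref{semi}, applied with
$F+\alpha^2p+h\,g\cdot\chi$ in place of $F$, gives
\begin{equation}\label{bdd}
\|u\|+\|\rho^{-1}\nabla p\|+\|\rho^{-1}v\|_{L^2(\Omega_\delta)}
+\|\rho^{-2}p_y\|_{L^2(\Omega_\delta)}\le C\,.
\end{equation}

\emph{Step 1: The limit in the interior.} Let $(u_\infty,p_\infty)$ be a weak
limit of $(u,p)$ in $L^2\times H^1$. Then $p_\infty\in\mathcal H$, and
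\[
iUu_\infty+\nabla p_\infty=0\,,\qquad
\Delta p_\infty+2i\nabla U\cdot u_\infty=\alpha^2p_\infty\,.
\]
Eliminating $u_\infty$ and using Lemma \ref{outer}(i), we get $p_\infty=0$. By
Rellich's theorem,
\begin{equation}\label{int0}
\|p\|\to0\,.
\end{equation}

\emph{Step 2: The limit on the wall.} Near $\Gamma_j$, consider
\[
\hat p=h^{-1/2}p\,,\qquad\hat w=h^{1/2}w\,,\qquad\hat v=h^{-1/2}v\,,\qquad
\hat q=h^{-3/2}p_y
\]
as functions of $(\theta,Y)$, where $Y=y/h$. By \eqref{norm} and \eqref{bdd}, the
functions $r^{-1}\hat p$, $r^{-1}\hat p_\theta$, $\hat w$, $r^{-1}\hat v$ and
$r^{-2}\hat q$ are bounded in $L^2(\Gamma_j\times(0,\delta/h))$. Let $P,W,V,q$ be
local weak limits of $\hat p,\hat w,\hat v,\hat q$. They obey the same bounds on
$\Gamma_j\times\R_+$.

Since $\hat p_Y=h^2\hat q$, the limit $P$ depends on $\theta$ only, and $\hat p$
is bounded in $H^1(\Gamma_j\times(0,1))$. The trace map is compact, so
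\begin{equation}\label{trace}
h^{-1/2}p|_{\Gamma_j}\to P\ \text{ in }L^2(\Gamma_j)\,,\qquad
\int_{\Gamma_j}P\,d\theta=0\,.
\end{equation}

Multiply \eqref{loca}, \eqref{locb} and \eqref{locc} (where $F$ is now
$F+hg_j$) by $h^{-1/2}$, $h^{-3/2}$ and $h^{-1/2}$ respectively. Integrate
against test functions of $(\theta,Y)$ and move all derivatives onto them. The
data $f,F$ disappear in the limit by \eqref{N}. The terms with $\mathcal R_1$ and
$\mathcal R_2$ are $\OO(h)$; here it is essential that $\mathcal R_2u$ does not
contain $w_y$. We obtain
\begin{equation}\label{lim}
\A W+P'=0\,,\qquad\A V+q=0\,,\qquad P''+q_Y+2i(sV+s'YW)=m\,,
\end{equation}
where $m=\alpha^2P+\hat g_j$.

The boundary conditions survive in the limit. Indeed $w=v=v_y=0$ on the wall. In
\eqref{loca} we may therefore use any test function that vanishes at $Y=0$, and
in \eqref{locb} any test function smooth up to $Y=0$, without producing boundary
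terms. Hence $W=V=V_Y=0$ at $Y=0$ for almost every $\theta$.

Integrating the last equation in \eqref{lim} against a test function of $Y$ shows
that $P\in H^2(\Gamma_j)$. The first equation gives $W=-P'\Psi$. The other two
then show that, for almost every $\theta$, $V_{YY}$ is tempered and
\[
\mathcal QV=m-P''+2is'P'\,Y\Psi\,.
\]
Thus $V$ has the form \eqref{V}. Since $r^{-1}V\in L^2$, we must have $\gamma=0$,
and \eqref{wall} reads
\[
(\Theta P')'=\Theta\,(\alpha^2P+\hat g_j)\,.
\]
Recall that $\Re\Theta>0$. If $\alpha=0$, integration gives $\hat g_j=0$, and
testing against $P$ gives $P'=0$. If $\alpha>0$, testing against
$P+\alpha^{-2}\hat g_j$ shows that this function vanishes. As $P$ has mean zero,
in both cases $P=0$ and $\hat g_j=0$.

\emph{Step 3: Conclusion.} By \eqref{hardy}, for small $\epsilon>0$,
\[
\|\rho^{-1}p\|\le Ch^{-1/2}\|p\|_{L^2(\partial\Omega)}
+C\|p_y\|_{L^2(\Omega_\epsilon)}+C_\epsilon\|p\|\,.
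\]
The first and third terms tend to zero by \eqref{trace} and \eqref{int0}. The
second is at most $C(\epsilon+h)$ by \eqref{bdd}. Hence $\|\rho^{-1}p\|\to0$.
Since also $\hat g=0$, this contradicts \eqref{norm}.
\end{proof}

\subsection{The dispersion relation}

\begin{proposition}\label{disp}
Given $\alpha_0$ and $\Upsilon$, there exist positive $h_0$ and $C$ such that,
for $h\le h_0$ and $0<\alpha\le\alpha_0$, there is an $N\times N$ matrix
${\bf E}(z)$, holomorphic near $K_\Upsilon$, with the following properties. The
eigenvalues of $\mathfrak T_{\alpha,R}$ with $z\in K_\Upsilon$ correspond, with
multiplicity, to the zeros of $\det{\bf E}$. Moreover, on $K_\Upsilon$,
\begin{equation}\label{E}
{\bf E}(z){\bf 1}=-a{\bf 1}\,,\qquad
|{\bf E}(z)-{\bf M}(z)+a|\le Ch^{1/2}(1+a)\,.
\end{equation}
\end{proposition}

\begin{proof}
We first check that
$\B_{z,\alpha}:\mathcal X\to\mathcal Y=H^1(\Omega;\C^2)\times L^2(\Omega)$ is
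Fredholm of index zero. Up to a compact operator it is
$(u,p)\mapsto(-h^3\Delta u+\nabla p,\Delta p)$. Compose this with the isomorphism
\[
\mathcal Y\ni(f,F)\mapsto\big(f\,,\ h^{-3}\Delta_D^{-1}(F-\Div f)\big)
\in H^1\times(H^2\cap H^1_0)\,,
\]
where $\Delta_D$ is the Dirichlet Laplacian. The result is the Stokes operator
$(u,p)\mapsto(-h^3\Delta u+\nabla p,\Div u)$. Its kernel consists of the constant
pressures, and its range of the pairs whose second component has mean zero
\cite[Chapter I, \S2]{Te}. So the index is zero.

It follows that the Grushin operator
\[
(u,p,g)\mapsto\big(\B_{z,\alpha}(u,p)-(0,h\,g\cdot\chi)\,,\ [p]\big)\,,\qquad
\mathcal X\times\C^N\to\mathcal Y\times\C^N\,,
\]
has index zero. It is injective by Proposition \ref{unif} and \eqref{dir1}, and
hence invertible. For each $b$ there is thus a unique $(u,p,g)$ with
\[
\B_{z,\alpha}(u,p)=(0,h\,g\cdot\chi)\,,\qquad[p]=b\,,
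\]
and we set ${\bf E}(z)b=g$. By the Schur complement formula \cite{SZ}, the
families $\B_{z,\alpha}$ and ${\bf E}(z)$ are equivalent, after adding identity
blocks, through invertible holomorphic factors. They therefore have the same
partial multiplicities, whose sum is the order of the zero of $\det{\bf E}$
\cite{GS}. We saw in Section 2 that the Jordan chains of $\B_{z,\alpha}$ are
those of $\mathfrak T_{\alpha,R}$.

The solution $(u,p,g)=(0,1,-a{\bf 1})$ gives the first part of \eqref{E}. For the
second, subtract the quasimode of Proposition \ref{quasi} from $(u,p,g)$ and
apply Proposition \ref{unif}. This gives
$h^{1/2}|g-g^{app}|\le C(h+\alpha^2)|b|=Ch(1+a)|b|$.
\end{proof}

\paragraph{Proof of Theorem \ref{count}.}
Let $\tilde{\bf E}$ and $\tilde{\bf M}$ be the maps induced on
$\C^N/\C{\bf 1}$, so that $\det{\bf E}=-a\det\tilde{\bf E}$. If $N=1$, then
${\bf E}=-a\ne0$ and there is no eigenvalue.

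Let $N\ge2$. By \eqref{Mas}, $z^{-1}\tilde{\bf M}(z)$ converges, as
$|z|\to\infty$ in $\Sigma$, to an invertible map with eigenvalues
$\mu_1,\dots,\mu_{N-1}$. After a last enlargement of $z_0$,
\begin{equation}\label{Minv}
|\tilde{\bf M}(z)|\le C_0|z|\,,\qquad|\tilde{\bf M}(z)^{-1}|\le C_0|z|^{-1}
\qquad\text{on }\Sigma\,.
\end{equation}
By \eqref{E} and \eqref{Minv}, for small $h$ the map $\tilde{\bf E}(z)$ can be
singular only if $|z|/(2C_0)\le a\le2C_0|z|$. In view of \eqref{scal}, this
proves (i).

To prove (ii), consider the zeros of $\det(\tilde{\bf M}(z)-a)$ in $\Sigma$. By
\eqref{Minv} they satisfy $C_0^{-1}\le|z|/a\le C_0$. As $a\to\infty$,
\[
\det\big(a^{-1}\tilde{\bf M}(a\zeta)-1\big)\to\prod_{n=1}^{N-1}(\mu_n\zeta-1)
\]
uniformly for $(2C_0)^{-1}\le|\zeta|\le2C_0$ and
$-\pi/12\le\arg\zeta\le13\pi/12$. By Rouch\'e's theorem, for large $a$ there are
exactly $N-1$ zeros $z_n(a)$ in $\Sigma$, and $z_n(a)/a\to1/\mu_n$.

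Let $z=z_n(a)$ and choose a unit vector $b$ with ${\bf M}(z)b=ab$. By
\eqref{Mas},
\[
z\,\langle{\bf C}b,b\rangle=a\,\langle{\bf S}b,b\rangle
+a\,\nu(z)\langle{\bf L}b,b\rangle+\OO(a^{-2})\,.
\]
The three quadratic forms are real, and the last two are bounded away from zero.
The leading order gives
$\langle{\bf C}b,b\rangle=(\mu_n+o(1))\langle{\bf S}b,b\rangle$. Since
$\Im\nu(z)=(2^{-1/2}+o(1))(\mu_n/a)^{3/2}$, the imaginary part gives
\[
\Im z=\Big(\frac{\mu_n}{2a}\Big)^{1/2}
\Big(\frac{\langle{\bf L}b,b\rangle}{\langle{\bf S}b,b\rangle}+o(1)\Big)\,.
\]
By \eqref{CSL}, $s_-{\bf S}\le{\bf L}\le s_+{\bf S}$. This proves \eqref{zn}, and
shows that $\Im z_n(a)>0$ and $|z_n(a)|>z_0$ for $a\ge a_0$.

Now fix $a\ge a_0$ and $\Upsilon>\max|z_n(a)|$. Then all the $z_n(a)$ lie in the
interior of $K_\Upsilon$. By \eqref{E}, $\det\tilde{\bf E}$ converges to
$\det(\tilde{\bf M}-a)$ uniformly on $K_\Upsilon$ as $h\to0$. Rouch\'e's theorem
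and Proposition \ref{disp} give (ii). \hfill$\Box$

\paragraph{Proof of Theorem \ref{main}.}
Let $k\ge k_0:=a_0^{3/7}$ and $\alpha=kR^{-1/7}$. Then $a=k^{7/3}$ is fixed and
$h=k^{-1/3}R^{-2/7}\to0$. By Theorem \ref{count}(ii) and \eqref{scal}, there are
$N-1$ eigenvalues with
\[
\Re\Lambda_n=-k^{2/3}\big(\Im z_n(k^{7/3})+o(1)\big)R^{-3/7}
\qquad\text{as }R\to\infty\,,
\]
and $\Im z_n(k^{7/3})>0$. Finally, a smooth bounded planar domain that is not
simply connected has $N\ge2$. \hfill$\Box$

\end{document}
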